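\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Gr}{\mathcal{Q}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bt}{\boldsymbol{\tau}}

\begin{document}
\title{Strong ultrametricity for Gibbs measures and near-ground states
of generic mixed $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove strong ultrametricity for generic mixed $p$-spin models without
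external field, with Ising or spherical spins and at every temperature: the
Gibbs probability that three configurations violate the ultrametric inequality
by a fixed amount is exponentially small in the number of spins. At zero
temperature, we show that all triples of near-ground states are simultaneously
approximately ultrametric. The bound at positive temperature extends to generic
even Ising models with an external field. The proof duplicates a replica inside
an event of subexponentially small probability, by Gaussian integration by
parts under a measure in which this replica has a small weight.
\end{abstract}
{\scriptsize\tableofcontents}

\section{Introduction}
\subsection{Some background on spin glasses, overlaps, and ultrametricity}
\label{sec:model}
Let $\Sigma_N$ be the cube $\{-1,1\}^N$ (the Ising case) or the sphere of
radius $\sqrt N$ in $\mathbb R^N$ (the spherical case), with uniform
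probability measure $\lambda_N$. The overlap of two configurations is
$R(\sigma,\tau)=\sigma\cdot\tau/N$. From independent standard Gaussian
variables $J_{i_1,\ldots,i_p}$, one defines
\[H_{N,p}(\sigma)=N^{-(p-1)/2}\sum_{i_1,\ldots,i_p=1}^N
J_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}.\]
Let $c_p\geq0$ satisfy $\sum_{p\geq2}2^pc_p^2<\infty$, and let
$h\in\mathbb R$. The mixed $p$-spin Hamiltonian with external field $h$ is
\[H_N(\sigma)=H^0_N(\sigma)+h\sum_{i=1}^N\sigma_i,\qquad
H^0_N=\sum_{p\geq2}c_pH_{N,p}.\]
Its covariance is $N\xi(R(\sigma,\tau))$, where $\xi(x)=\sum_pc_p^2x^p$. For
$\beta\in(0,\infty)$, the Gibbs measure $G_N$ is the probability measure
proportional to $e^{\beta H_N}\lambda_N$. Independent samples from $G_N$ are
called replicas.

The model is called \emph{generic} if $\sum_{p\text{ even},\,c_p>0}1/p=\infty$
and one of the following two conditions holds:
\begin{itemize}
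\item $\sum_{p\text{ odd},\,c_p>0}1/p=\infty$. Then we set $\ell=1$ and
$I=[-1,1]$.
\item $c_p=0$ for all odd $p$. Then the model is called even, and we set
$\ell=2$ and $I=[0,1]$.
\end{itemize}
Every model can be made generic by an arbitrarily small change of its
coefficients. We write
\[\rho(\sigma,\tau)=R(\sigma,\tau)^\ell,\qquad
\rho_{ij}=\rho(\sigma^i,\sigma^j),\qquad R_{ij}=R(\sigma^i,\sigma^j).\]
The square in the even case removes the symmetry $\sigma\mapsto-\sigma$ of
$H^0_N$. In both cases, $\rho$ is a positive semidefinite kernel with values in
$I$ and $\rho(\sigma,\sigma)=1$.

M\'ezard et al.\ \cite{MPSTV} predicted that replicas are arranged like the
leaves of a tree. In terms of the set
\[V_N(\eta)=\{(\sigma^1,\sigma^2,\sigma^3)\in\Sigma_N^3:
\rho_{12}\leq\min(\rho_{13},\rho_{23})-\eta\},\]
this means that
\begin{equation}\label{eq:weak}
\lim_{N\to\infty}\E G_N^{\otimes3}(V_N(\eta))=0\quad\text{for all }\eta>0.
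\end{equation}
Panchenko \cite{Pan13} deduced ultrametricity from the Ghirlanda--Guerra
identities \cite{GG}. As generic models satisfy these identities in the limit
\cite{Pan10}, they satisfy \eqref{eq:weak}.

\subsection{The exponential bound}
Statement \eqref{eq:weak} allows non-ultrametric triples to have probability
$e^{-o(N)}$. Three copies of the system could then be forced into a
non-ultrametric position without changing their limiting free energy.
\emph{Strong ultrametricity} is the assertion that this cannot happen: for each
$\eta>0$, there exists $\delta>0$ with
\begin{equation}\label{eq:strong}
\E G_N^{\otimes3}(V_N(\eta))\leq e^{-\delta N}\quad\text{for all large }N.
\end{equation}
The free energy cost of such violations was studied with the replica method by
Franz, Parisi, and Virasoro \cite{FPV}. The mathematical problem is discussed
by Panchenko and Talagrand \cite{PT} and posed in Talagrand
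\cite[Section 15.7]{Tal11}. The approach there is to bound the free energy of
coupled systems by interpolation, and the obstacle is the choice of the
parameters in these bounds. It is also shown in \cite{PT} that the spherical
pure $2$-spin model is ultrametric only in the weak sense. Hence
\eqref{eq:strong} requires an assumption on the model. As far as we know, the
problem has remained open for generic models, apart from special regimes such
as high temperature.

In Theorem~\ref{thm:gibbs}, we prove \eqref{eq:strong} for all generic models
with $h=0$ and all $\beta$. No assumption on the type of replica symmetry
breaking is made. Theorem~\ref{thm:field} covers generic even Ising models with
$h\neq0$. For the other generic models with a field, we obtain only the partial
result in Theorem~\ref{thm:free}(i). Non-generic models, among them the
Sherrington--Kirkpatrick model, are not covered.

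We follow the plan of \cite{Pan13}: a replica is duplicated many times, and the
barycenters of the duplicates are compared. The new step is
Proposition~\ref{prop:dup}, which performs the duplication on events of
probability $e^{-o(N)}$, where the limiting Ghirlanda--Guerra identities carry
no information. Let $W$ be the Gibbs probability that an $n$-th replica
completes $n-1$ given replicas to a prescribed pattern of overlaps. We reweight
the $n-1$ replicas by $W^\theta$ with a small $\theta>0$, and then sample two
completions. Exponentially unlikely events remain unlikely under this measure,
so a completion still has the energies of a typical replica. Integration by
parts shows that these energies are too large unless the two completions can be
far apart.

\subsection{Near-ground states}
At zero temperature, the counterpart of \eqref{eq:strong} is a statement on
the geometry of a level set. Theorem~\ref{thm:ground} says that for generic
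models with $h=0$ and small $\delta>0$, with probability exponentially close to
one, \emph{no} triple of configurations in the set
\[\{\sigma\in\Sigma_N:H_N(\sigma)\geq\max H_N-\delta N\}\]
lies in $V_N(\eta)$. Thus the tree structure is not restricted to
configurations that are sampled from a particular measure.

We treat both cases together by allowing $\beta=\infty$.
Sections~\ref{sec:cost} and \ref{sec:parisi} contain the definitions and the
input from the Parisi formula. The structural result is stated in
Section~\ref{sec:free} and applied in Section~\ref{sec:appl}. The longer proofs
are collected in Sections~\ref{sec:proofs} and \ref{sec:proofs-parisi}.

\subsection{Additional related literature}
Jagannath \cite{Jag} decomposes Gibbs measures at finite $N$ into nested
clusters. Chatterjee and Sloman \cite{CS} construct approximating trees from
ultrametricity on average, and Yim \cite{Yim} gives a quantitative version.
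These results describe all but a small fraction of the mass.

Subag \cite{Sub24} studies overlaps that many replicas can share with
probability $e^{-o(N)}$, see also Chen, Panchenko, and Subag \cite{CPS}. Our
free matrices are a variant of this notion. Ultrametric trees of nearly optimal
points are constructed in \cite{Sub24} and by Huang and Sellke \cite{HS}. These
are existence results, whereas we exclude all non-ultrametric arrangements.
Overlaps of pairs of near-ground states are studied in \cite{AC18,CHL}. For
pure spherical models with $p\geq3$ and for mixtures close to them, the
geometry at low temperature is described in \cite{Sub17,BSZ} by counting
critical points.

\section{Overlap matrices and their cost}
\label{sec:cost}
From now on, we fix a generic model and $\beta\in(0,\infty]$. For a continuous
function $f$ on $\Sigma_N$, let
\[F_N(f)=\frac1{\beta N}\log\int e^{\beta f}d\lambda_N\quad(\beta<\infty),
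\qquad F_N(f)=\frac1N\max f\quad(\beta=\infty).\]
We write $\Lambda(\sigma)=(\max H_N-H_N(\sigma))/N$. The \emph{cost} of a Borel
set $A\subset\Sigma_N^n$ is the following element of $[0,\infty]$:
\[D_N(A)=-\frac1{\beta N}\log G_N^{\otimes n}(A)\quad(\beta<\infty),\qquad
D_N(A)=\inf_{\bs\in A}\sum_{j=1}^n\Lambda(\sigma^j)\quad(\beta=\infty).\]

We use three standard consequences of Dudley's entropy bound and Gaussian
concentration \cite{AT}. They do not require genericity or a sign condition on
the coefficients.
\begin{itemize}
\item[(G1)] $\sup_N\E[(\max|H^0_N|/N)^2]<\infty$.
\item[(G2)] For each $t>0$, there exists $\kappa\in(0,1)$ such that with
probability tending to one, $|H_N(\sigma)-H_N(\tau)|\leq tN$ whenever
$|\sigma-\tau|\leq\kappa\sqrt N$.
\item[(G3)] $\P(|F_N(H_N)-\E F_N(H_N)|\geq t)\leq2e^{-Nt^2/C}$ for all $t>0$.
For deterministic $A\subset\Sigma_N^n$, either $D_N(A)$ is identically
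infinite, or it satisfies the same bound. Here $C$ depends only on $\xi$ and
$n$.
\end{itemize}

Let $\Gr_n$ be the compact set of positive semidefinite $n\times n$ matrices
with unit diagonal and entries in $I$. We identify a set $U\subset\Gr_n$ with
the sequence of the sets $\{\bs\in\Sigma_N^n:(\rho_{ij})_{i,j\leq n}\in U\}$.

\begin{defi}
A sequence of possibly random sets $A_N\subset\Sigma_N^n$ is \emph{costly} if
there exists $\delta>0$ such that $\P(D_N(A_N)\leq\delta)\leq e^{-\delta N}$
for all large $N$. A matrix $Q\in\Gr_n$ is \emph{free} if none of its
neighborhoods in $\Gr_n$ is costly.
\end{defi}

For $\beta<\infty$, Markov's inequality shows that $A_N$ is costly if and only
if $\E G_N^{\otimes n}(A_N)$ decays exponentially.

\begin{lem}\label{lem:free}
\begin{itemize}
\item[(i)] The free matrices form a closed subset of $\Gr_n$. Freeness is
preserved under permutations of the indices and under passing to principal
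submatrices.
\item[(ii)] A compact subset of $\Gr_n$ that contains no free matrix is costly.
\item[(iii)] If $U$ is a closed neighborhood of a free matrix, then
$D_N(U)\to0$ in probability along a subsequence.
\end{itemize}
\end{lem}
\begin{proof}
Subsets and finite unions of costly sets are costly, and
$D_N(A\times\Sigma_N)=D_N(A)$. This gives (i) and (ii). If
$\liminf_N\E D_N(U)>0$, then $U$ is costly by (G3). As $D_N(U)\geq0$, assertion
(iii) follows.
\end{proof}

\section{Input from the Parisi formula}
\label{sec:parisi}
\subsection{Preliminaries}
We recall the formulas for $F(\xi)=\lim_N\E F_N(H_N)$. They also hold for
non-generic $\xi\neq0$.

In the Ising case, let $L=\xi'(1)$ and let $q:[0,L]\to[0,1]$ be the inverse of
$\xi'$. For a non-decreasing, right-continuous, integrable function
$g:[0,L)\to[0,\infty)$ with $g\leq\beta$, let $\Phi_g$ be the solution of
\[\partial_r\Phi+\tfrac12\big(\partial_x^2\Phi+g(r)(\partial_x\Phi)^2\big)=0,
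\qquad\Phi(L,x)=\beta^{-1}\log\cosh(\beta x),\]
where the terminal condition is $|x|$ if $\beta=\infty$. For step functions
$g$, the solution is given by the Cole--Hopf transformation. It is extended to
general $g$ by the estimate
\begin{equation}\label{eq:lip}
|\Phi_g(r,x)-\Phi_{\tilde g}(r,x)|\leq\frac12\int_r^L|g-\tilde g|.
\end{equation}
The function $\Phi_g$ is continuous, and it is even, convex, and $1$-Lipschitz
in $x$. The Parisi formula, written in the time variable $r=\xi'(t)$, states
that
\begin{equation}\label{eq:parisi}
F(\xi)=\min_g\Big\{\Phi_g(0,h)-\frac12\int_0^Lq(r)g(r)\,dr\Big\}.
\end{equation}
See \cite{Tal06a,Pan14} for $\beta<\infty$ and \cite{AC17} for $\beta=\infty$.
We fix a minimizer $g$ and set $\gamma=g\circ\xi'$.

In the spherical case, the formula is
\begin{equation}\label{eq:cs}
F(\xi)=\min_{\gamma,\Delta}\frac12\Big\{\int_0^1\xi'(t)\gamma(t)\,dt
+\xi'(1)\Delta+h^2\Gamma(0)
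+\int_0^1\Big(\frac1{\Gamma(t)}-\frac1{\beta(1-t)}\Big)dt\Big\},
\end{equation}
where $\gamma:[0,1)\to[0,\infty)$ is non-decreasing, right-continuous, and
integrable, and $\Gamma(t)=\Delta+\int_t^1\gamma$. For $\beta<\infty$, one
requires $\Delta=0$ and $\gamma=\beta$ near $1$, see \cite{Tal06b,Chen13}. For
$\beta=\infty$, one requires $\Delta>0$ and sets $1/\beta=0$, see
\cite{ChenSen,JT}. Again we fix a minimizer.

In both cases, we set
\[q_0=\inf\{t\in[0,1):\gamma(t)>0\},\qquad\rho_0=q_0^\ell,\]
with $q_0=1$ if $\gamma=0$. For $\beta<\infty$, the function $\gamma/\beta$ is
the distribution function of the Parisi measure, and $q_0$ is the smallest
point of its support.

\subsection{Two properties of the minimizer}
\begin{prop}\label{prop:zero}
If $h=0$, then $q_0=0$.
\end{prop}

Let $K=\{k\geq1:\ell k\geq2,\ c_{\ell k}>0\}$, and let $\Pol$ be the linear
span of the monomials $x^k$, $k\in K$. With $\psi(x)=\sum_ka_kx^k\in\Pol$, we
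associate the Gaussian field
\[X_N^\psi=\sum_k\frac{a_k}{c_{\ell k}}H_{N,\ell k},\quad\text{so that}\quad
\E[X_N^\psi(\sigma)H^0_N(\tau)]=N\psi(\rho(\sigma,\tau)).\]
We also define a continuous linear functional on $C^1(I)$ by
\[\En(\psi)=\int_0^1\gamma(t)\,\frac d{dt}\psi(t^\ell)\,dt.\]

\begin{prop}\label{prop:energy}
Let $\psi\in\Pol$ satisfy $\psi'(1)=0$ and $\En(\psi)>0$. Then the sets
\[A_N^\psi=\{\sigma\in\Sigma_N:X_N^\psi(\sigma)\leq N\En(\psi)/2\}\]
are costly.
\end{prop}

\begin{rem}
Both propositions are of a known type. Proposition~\ref{prop:zero} is due to
Auffinger and Chen \cite{AC15} for Ising spins and $\beta<\infty$.
Concentration of energies is derived from differentiability of the free energy
e.\,g.\ in \cite{Pan10,AC18}. In Section~\ref{sec:proofs-parisi}, we give
proofs that cover all the cases we need. These are the only places in which
\eqref{eq:parisi} and \eqref{eq:cs} are used.
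\end{rem}

\section{The structure of free matrices}
\label{sec:free}
The next proposition is an analog for free matrices of the duplication property
in \cite{Pan13}.

\begin{prop}\label{prop:dup}
Let $n\geq2$, let $Q\in\Gr_n$ be free, and let $u\in(\rho_0,1)$ satisfy
$Q_{jn}<u$ for all $j<n$. Then there exists a free matrix $Q'\in\Gr_{n+1}$ with
\[Q'_{ij}=Q_{ij}\quad(i,j\leq n),\qquad Q'_{j,n+1}=Q_{jn}\quad(j<n),\qquad
Q'_{n,n+1}<u.\]
\end{prop}
We prove it in Sections~\ref{sec:test}--\ref{sec:dup-zero}. Let us call $Q$
\emph{ultrametric} if $Q_{ij}\geq\min(Q_{ik},Q_{jk})$ for all $i,j,k$.

\begin{thm}\label{thm:free}
Consider a generic Ising or spherical model, and let $\beta\in(0,\infty]$.
\begin{itemize}
\item[(i)] Every free matrix $Q\in\Gr_3$ with
$\max(Q_{12},Q_{13},Q_{23})\geq\rho_0$ is ultrametric.
\item[(ii)] If $h=0$, then every free matrix of any size is ultrametric and has
non-negative entries.
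\end{itemize}
\end{thm}
The proof is given in Section~\ref{sec:bary}.

\section{Application to Gibbs measures and near-ground states}
\label{sec:appl}
\subsection{Models without external field}
\begin{thm}\label{thm:gibbs}
Consider a generic Ising or spherical model with $h=0$ and $\beta<\infty$. For
each $\eta>0$, there exists $\delta>0$ such that for all large $N$,
\[\E G_N^{\otimes3}\big(\rho_{12}\leq\min(\rho_{13},\rho_{23})-\eta\big)
\leq e^{-\delta N}\quad\text{and}\quad
\E G_N^{\otimes2}(\rho_{12}\leq-\eta)\leq e^{-\delta N}.\]
\end{thm}

\begin{thm}\label{thm:ground}
Consider a generic Ising or spherical model with $h=0$. For each $\eta>0$,
there exists $\delta>0$ such that for all large $N$, the following holds with
probability at least $1-e^{-\delta N}$. All $\sigma^1,\sigma^2,\sigma^3$ with
$H_N(\sigma^j)\geq\max H_N-\delta N$ for $j=1,2,3$ satisfy
\[\rho_{12}>\min(\rho_{13},\rho_{23})-\eta\quad\text{and}\quad
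\rho_{12}>-\eta.\]
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:gibbs} and \ref{thm:ground}]
The sets $\{Q\in\Gr_3:Q_{12}\leq\min(Q_{13},Q_{23})-\eta\}$ and
$\{Q\in\Gr_2:Q_{12}\leq-\eta\}$ are compact. By Theorem~\ref{thm:free}(ii) and
Lemma~\ref{lem:free}(ii), they are costly. For $\beta<\infty$ and
$\beta=\infty$, respectively, this gives the two theorems after decreasing
$\delta$.
\end{proof}

\begin{rem}
The order $N$ of the exponent in Theorem~\ref{thm:gibbs} is optimal. For small
$\eta$, the set $V_N(\eta)$ has $\lambda_N^{\otimes3}$-measure at least
$e^{-CN}$, and the density of $G_N$ is at least $e^{-2\beta\max|H_N|}$. As our
proof uses compactness, it does not give the dependence of $\delta$ on $\eta$.
\end{rem}

\begin{rem}
Theorem~\ref{thm:ground} fails for the spherical pure $2$-spin model. There,
all configurations in the plane spanned by the top two eigenvectors have energy
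$\max H_N-o(N)$. This plane contains a triple with $R_{12}=0$ and
$R_{13}=R_{23}=1/\sqrt2$.
\end{rem}

The exponential bound makes ultrametricity stable under changes of the measure.
We denote relative entropy by $\mathrm{KL}$.

\begin{cor}
In the setting of Theorem~\ref{thm:gibbs}, for each $\eta>0$ there exists
$\delta>0$ such that for large $N$, with probability at least
$1-e^{-\delta N}$, all probability measures $\nu$ on $\Sigma_N$ satisfy
\[\nu^{\otimes3}(V_N(\eta))\leq
\frac{3\,\mathrm{KL}(\nu\,|\,G_N)+\log2}{\delta N}.\]
\end{cor}
\begin{proof}
By Markov's inequality, $G_N^{\otimes3}(V_N(\eta))\leq e^{-\delta N}$ with the
stated probability for some $\delta>0$. Now apply the entropy inequality
$\mu'(A)\log(1/\mu(A))\leq\mathrm{KL}(\mu'\,|\,\mu)+\log2$ to the threefold
products.
\end{proof}
In particular, \eqref{eq:weak} persists when any function of supremum norm
$o(N)$ is added to $H_N$, even one that is chosen depending on the disorder.

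\subsection{Even Ising models with external field}
\begin{thm}\label{thm:field}
Consider a generic even Ising model with $h\neq0$ and $\beta<\infty$. For each
$\eta>0$, there exists $\delta>0$ such that for all large $N$,
\[\E G_N^{\otimes3}\big(R_{12}\leq\min(R_{13},R_{23})-\eta\big)
\leq e^{-\delta N}.\]
\end{thm}
\begin{proof}
Talagrand's theorem on the positivity of the overlap
\cite[Section 14.10]{Tal11} states for even Ising models with $h\neq0$ that
$q_0>0$, and that $\E G_N^{\otimes2}(R_{12}\leq t)$ decays exponentially for
each $t<q_0$. Hence all entries of a free matrix are at least $q_0^2=\rho_0$.
By Theorem~\ref{thm:free}(i), all free matrices in $\Gr_3$ are ultrametric.
Thus the compact set
$\{Q\in\Gr_3:Q_{12}^{1/2}\leq\min(Q_{13}^{1/2},Q_{23}^{1/2})-\eta\}$ is costly.
Outside another costly set, the three overlaps are positive, so that
$R_{ij}=\rho_{ij}^{1/2}$.
\end{proof}

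\section{Proofs of the structural results}
\label{sec:proofs}
In Subsection~\ref{sec:test}, we prepare the proof of
Proposition~\ref{prop:dup}. We complete it in Subsection~\ref{sec:dup-pos} for
$\beta<\infty$ and in Subsection~\ref{sec:dup-zero} for $\beta=\infty$.

\subsection{A test polynomial and a costly set}
\label{sec:test}
By genericity and the M\"untz--Sz\'asz theorem, applied separately to even and
odd parts if $\ell=1$, we have for each integer $j\geq0$ that
\begin{equation}\label{eq:muntz}
\operatorname{span}\{x^{k-j}:k\in K,\ k>j\}\text{ is dense in }
\{f\in C(I):f(0)=0\}.
\end{equation}
We need the inequalities in the next lemma to hold exactly, as any error would
be multiplied by a large inverse temperature in Subsection~\ref{sec:dup-zero}.

\begin{lem}\label{lem:test}
Let $v\in(\rho_0,1)$, and let $E$ be a finite subset of $I\cap(-\infty,v)$.
Then there exists $\psi\in\Pol$ with $\En(\psi)>0$ and
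\[\psi\geq0\text{ on }I,\qquad\psi=0\text{ on }E,\qquad
\psi\geq1\text{ on }[v,1],\qquad\psi(1)=1,\qquad\psi'(1)=0.\]
\end{lem}
\begin{proof}
Choose $v_0$ with $\max(E\cup\{\rho_0\})<v_0<v$. Let $S$ be a smooth
non-decreasing function that equals $0$ on $(-\infty,v_0]$ and $1$ on
$[v,\infty)$. Then $\En(S)\geq\gamma(v_0^{1/\ell})>0$.

Choose $k_0\in K$ such that $x^{k_0}\geq0$ on $I$, and let
$E'=(E\setminus\{0\})\cup\{1\}$. Let $f\geq0$ be a smooth function on $I$ that
is constant near $0$, vanishes exactly on $E'$, and satisfies $f'=0$ and
$f''>0$ on $E'$. Multiplying $f$ by a small positive constant, we can assume
that $\En(S+x^{k_0}f)>0$. There exists $a>0$ with
$f(x)\geq a\operatorname{dist}(x,E')^2$ on $I$.

The function $f_0=x^{-k_0}S+f$ is smooth and constant near $0$. By
\eqref{eq:muntz} with $j=k_0+2$ and two integrations, the span of $1$ and the
monomials $x^{k-k_0}$ with $k\in K$, $k>k_0+2$, is dense in the Banach space of
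$C^2$ functions on $I$ whose first two derivatives vanish at $0$. A dense
linear subspace intersects every closed affine subspace of finite codimension
in a dense subset of the latter. Hence this span contains functions $f_m$ that
converge to $f_0$ in $C^2(I)$ and have the same values and first derivatives as
$f_0$ on $E'$. By Taylor's formula, for large $m$,
\[|f_m(x)-f_0(x)|\leq\tfrac12\|f_m''-f_0''\|_\infty
\operatorname{dist}(x,E')^2\leq f(x)\quad\text{for all }x\in I.\]
Then $\psi=x^{k_0}f_m\in\Pol$ satisfies $\psi\geq S$. It vanishes at $0$, and
it agrees with $S$ to first order on $E'$. Finally, $\En(\psi)>0$ for large $m$
by continuity of $\En$.
\end{proof}

Now let $Q$ and $u$ be as in Proposition~\ref{prop:dup}, and \emph{suppose that
no matrix $Q'$ with the asserted properties exists}. Let $E=\{Q_{jn}:j<n\}$,
choose $v$ with $\max(E\cup\{\rho_0\})<v<u$, and take $\psi$ from
Lemma~\ref{lem:test}. We abbreviate $X=X_N^\psi$ and $\En=\En(\psi)$.

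For $\varepsilon\geq0$, let $B_\varepsilon$ be the compact set of all
$Q'\in\Gr_{n+1}$ with
\[|Q'_{ij}-Q_{ij}|\leq\varepsilon\quad(i,j\leq n),\qquad
|Q'_{j,n+1}-Q_{jn}|\leq\varepsilon\quad(j<n),\qquad Q'_{n,n+1}\leq v.\]
These sets decrease to $B_0$, which contains no free matrix. By
Lemma~\ref{lem:free}(i) and (ii), we can fix $\varepsilon>0$ such that
$B_\varepsilon$ is costly. Using also Proposition~\ref{prop:energy}, we fix
$\delta>0$ with
\begin{equation}\label{eq:good}
\P\big(D_N(B_\varepsilon)>\delta\text{ and }D_N(A_N^\psi)>\delta\big)\to1.
\end{equation}

For $\alpha\in(0,\varepsilon/2]$, let $U_\alpha\subset\Gr_n$ be the set of
matrices whose entries differ from those of $Q$ by at most $\alpha$, and let
\[\omega(\alpha)=\max\{\psi(x):x\in I,\ \operatorname{dist}(x,E)\leq\alpha\}.\]
Then $\omega(\alpha)\to0$ as $\alpha\to0$. The parameter $\alpha$ will be
chosen last. Afterwards, we let $N\to\infty$ along a subsequence on which
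\begin{equation}\label{eq:sub}
D_N(U_\alpha)<\infty\quad\text{and}\quad D_N(U_\alpha)\to0
\text{ in probability.}
\end{equation}
Such a subsequence exists by Lemma~\ref{lem:free}(iii).

\subsection{Duplication at positive temperature}
\label{sec:dup-pos}
\begin{proof}[Proof of Proposition~\ref{prop:dup} for $\beta<\infty$]
Choose $\theta\in(0,1)$ and $\alpha$ such that
\begin{equation}\label{eq:choice}
\beta\big(n\omega(\alpha)+\theta\big)<\En/2.
\end{equation}
For $\bs=(\sigma^1,\ldots,\sigma^{n-1})$, let $C(\bs)$ be the set of those
$\sigma^n$ for which the overlap matrix of $(\bs,\sigma^n)$ lies in $U_\alpha$.
This set does not depend on the disorder. Let
\[W(\bs)=G_N(C(\bs)),\qquad T=\int W^\theta\,dG_N^{\otimes(n-1)}.\]
As $W\leq1$, we have
$T\geq\int W\,dG_N^{\otimes(n-1)}=e^{-\beta ND_N(U_\alpha)}$. Let $\pi$ be the
probability measure on $\Sigma_N^{n+1}$ whose density with respect to
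$G_N^{\otimes(n+1)}$ is
\[T^{-1}W(\bs)^{\theta-2}\,\one\{\sigma^n,\sigma^{n+1}\in C(\bs)\}\]
on $\{W>0\}$, and zero elsewhere.

First we show that costly sets are unlikely under $\pi$. For
$A\subset\Sigma_N^{n+1}$ and $w\in(0,1)$, splitting according to whether
$W\leq w$ gives
\[\pi(A)\leq T^{-1}\big(w^\theta+w^{-2}G_N^{\otimes(n+1)}(A)\big).\]
If $D_N(A)>\delta$, then the choice $w=e^{-\beta\delta N/3}$ yields
\[\pi(A)\leq2\exp\big(\beta N(D_N(U_\alpha)-\theta\delta/3)\big).\]
Hence, by \eqref{eq:good} and \eqref{eq:sub},
\begin{equation}\label{eq:unlikely}
\E\pi(B_\varepsilon)\to0\quad\text{and}\quad\E\pi(\sigma^n\in A_N^\psi)\to0.
\end{equation}
The second convergence, (G1) for the field $X$, and the Cauchy--Schwarz
inequality imply
\begin{equation}\label{eq:lower}
\liminf_N\frac1N\E\int X(\sigma^n)\,d\pi\geq\En/2.
\end{equation}

Now we compute this expectation by Gaussian integration by parts. With
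$Z(\bs)=\int_{C(\bs)}e^{\beta H_N}d\lambda_N$, the density of $(\bs,\sigma^n)$
under $\pi$ with respect to $\lambda_N^{\otimes n}$ is
\begin{equation}\label{eq:density}
\frac{\one\{\sigma^n\in C(\bs)\}\,Z(\bs)^{\theta-1}
\exp\big(\beta\sum_{j\leq n}H_N(\sigma^j)\big)}
{\int Z(\bt)^\theta\exp\big(\beta\sum_{j<n}H_N(\tau^j)\big)\,
\lambda_N^{\otimes(n-1)}(d\bt)}
\end{equation}
on the deterministic set $\{\lambda_N(C(\bs))>0\}$. The field $X$ involves
finitely many Gaussian variables, and for fixed $N$, the logarithmic
derivatives of \eqref{eq:density} in these variables are bounded. Integration
by parts therefore replaces the factor $X(\sigma^n)$ by the logarithmic
derivative of \eqref{eq:density} with respect to $H_N$ in the direction
$N\psi(\rho(\sigma^n,\cdot))$. Let $\langle\cdot\rangle$ denote the average
over independent samples $(\sigma^j)_{j\leq n+1}$ and $(\tau^j)_{j\leq n+1}$
from $\pi$. We obtain
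\begin{align*}
\frac1N\E\langle X(\sigma^n)\rangle=\beta\,\E\Big\langle
&\sum_{j<n}\psi(\rho_{jn})+\psi(1)-(1-\theta)\psi(\rho_{n,n+1})\\
&-\sum_{j<n}\psi(\rho(\sigma^n,\tau^j))
-\theta\psi(\rho(\sigma^n,\tau^n))\Big\rangle.
\end{align*}
The second line, which comes from the denominator, is non-positive as
$\psi\geq0$. The first sum is at most $n\omega(\alpha)$. By
Lemma~\ref{lem:test},
\[\psi(1)-(1-\theta)\psi(\rho_{n,n+1})\leq\theta+\one\{\rho_{n,n+1}<v\}.\]
As $\sigma^n,\sigma^{n+1}\in C(\bs)$, the inequality $\rho_{n,n+1}<v$ implies
that the overlap matrix of the sample lies in $B_\varepsilon$. Hence
\[\frac1N\E\langle X(\sigma^n)\rangle
\leq\beta\big(n\omega(\alpha)+\theta+\E\pi(B_\varepsilon)\big).\]
By \eqref{eq:choice} and \eqref{eq:unlikely}, this contradicts
\eqref{eq:lower}.
\end{proof}

\subsection{Duplication at zero temperature}
\label{sec:dup-zero}
For $\beta=\infty$, condition \eqref{eq:choice} cannot be satisfied. Instead,
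we take two independent $n$-tuples that nearly maximize a weighted sum of
energies in which the last configuration has a small weight. We will see that
they differ in the last configuration much more often than in the first $n-1$
configurations. Distinct weights prevent the latter from being permuted, as the
next lemma shows.

We call two tuples $\bs,\bt\in\Sigma_N^n$ \emph{distant} if
$2-2\rho(\sigma^j,\tau^j)\geq\varepsilon^2/4$ for some $j<n$. Let
\[d_0(\bs,\bt)^2=\frac1N\E\Big[\Big(\sum_{j<n}2^j
\big(H^0_N(\sigma^j)-H^0_N(\tau^j)\big)\Big)^2\Big].\]

\begin{lem}\label{lem:distant}
There exists $d_*>0$, depending only on $\xi$, $n$, and $\varepsilon$, such
that $d_0(\bs,\bt)\geq d_*$ for all distant $\bs,\bt$.
\end{lem}
\begin{proof}
Represent a matrix in $\Gr_{2n-2}$ as the Gram matrix of unit vectors
$x_j,y_j$, $j<n$, and consider
\begin{equation}\label{eq:tensor}
\sum_{k\in K}c_{\ell k}^2\Big\|\sum_{j<n}2^j
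\big(x_j^{\otimes k}-y_j^{\otimes k}\big)\Big\|^2.
\end{equation}
This is a continuous function on $\Gr_{2n-2}$. At the overlap matrix of
$(\sigma^j,\tau^j)_{j<n}$, it equals $d_0(\bs,\bt)^2$. By compactness, it
suffices to show that it vanishes only if $x_i=y_i$ for all $i<n$.

If \eqref{eq:tensor} vanishes, then taking inner products with
$x_i^{\otimes k}$ gives
\[\sum_{j<n}2^jf(x_j\cdot x_i)=\sum_{j<n}2^jf(y_j\cdot x_i)\]
for all $f\in\Pol$. This also holds for constant $f$, hence for all $f\in C(I)$
by \eqref{eq:muntz}. Thus the two sides are integrals against the same measure.
Comparing the masses at $1$ and using the uniqueness of binary expansions, we
obtain $\{j:x_j=x_i\}=\{j:y_j=x_i\}$. In particular, $y_i=x_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dup} for $\beta=\infty$]
Let $M=\sup_N\E\max|H^0_N|/N$ and $M'=2^{n+3}M/d_*^2$. We choose the parameters
in the following order:
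\begin{itemize}
\item $\theta\in(0,1)$ with $2\theta\sqrt{\xi(1)}\leq d_*/2$ and
$\theta M'<\En/4$,
\item $\kappa$ as in (G2) for $t=2^{-n}\theta\delta/6$,
\item $b>0$ with $b\theta\delta/6>n\log(3/\kappa)$,
\item $\alpha\in(0,\varepsilon/2]$ with $2^nb\,\omega(\alpha)<\En/4$.
\end{itemize}
Among the $n$-tuples with overlap matrix in $U_\alpha$, we fix a deterministic
maximal $\kappa\sqrt N$-separated subset $\Net$ for the distance
$\max_j|\sigma^j-\tau^j|$. It is nonempty by \eqref{eq:sub}, and a comparison
of volumes gives $\#\Net\leq(3/\kappa)^{nN}$. Let $w_j=2^j$ for $j<n$ and
$w_n=\theta$, so that $\sum_jw_j\leq2^n$. Let $\pi$ be the probability measure
on $\Net$ with weights proportional to
\[\exp\Big(b\sum_{j\leq n}w_jH_N(\sigma^j)\Big).\]
We denote by $\bs,\bt$ two independent samples from $\pi$, by
$\langle\cdot\rangle$ the average over them, and by $\mathbf P$ their joint law
with the disorder.

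First we show that the samples consist of near-ground states. By \eqref{eq:sub}
and (G2), with probability tending to one,
\[\min_{\bs\in\Net}\sum_jw_j\Lambda(\sigma^j)
\leq2^n\big(D_N(U_\alpha)+t\big)\leq\theta\delta/3.\]
The tuples for which the sum exceeds this minimum by more than $\theta\delta/6$
have $\pi$-measure at most $\#\Net\,e^{-bN\theta\delta/6}$, which tends to
zero. As $w_j\geq\theta$ for all $j$, it follows that
$\mathbf P(\sum_j\Lambda(\sigma^j)\leq\delta/2)\to1$. The same holds for $\bt$.
By \eqref{eq:good},
\begin{equation}\label{eq:unlikely0}
\mathbf P\big((\sigma^1,\ldots,\sigma^n,\tau^n)\in B_\varepsilon\big)\to0
\quad\text{and}\quad\mathbf P(\sigma^n\in A_N^\psi)\to0.
\end{equation}
As before, the second convergence implies \eqref{eq:lower}.

Next we bound the probability that $\bs$ and $\bt$ are distant. Let
$Y(\bs)=\sum_{j\leq n}w_jH^0_N(\sigma^j)$, and define the deterministic
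function $d$ by $d(\bs,\bt)^2=\E[(Y(\bs)-Y(\bt))^2]/N$ for fixed tuples.
Gaussian integration by parts gives
\[\frac b2\,\E\langle d(\bs,\bt)^2\rangle=\frac1N\E\langle Y(\bs)\rangle
\leq2^nM.\]
For distant tuples, $d\geq d_0-2\theta\sqrt{\xi(1)}\geq d_*/2$ by
Lemma~\ref{lem:distant}. Markov's inequality yields
\begin{equation}\label{eq:distant}
b\,\mathbf P(\bs,\bt\text{ are distant})\leq M'.
\end{equation}

A second integration by parts and the properties of $\psi$ give
\begin{align}
\frac1N\E\langle X(\sigma^n)\rangle
&=b\sum_{j\leq n}w_j\,\E\big\langle\psi(\rho(\sigma^n,\sigma^j))
-\psi(\rho(\sigma^n,\tau^j))\big\rangle\notag\\
&\leq2^nb\,\omega(\alpha)
+\theta b\,\mathbf P\big(\rho(\sigma^n,\tau^n)<v\big).\label{eq:upper0}
\end{align}
If $\bs$ and $\bt$ are not distant, then the Cauchy--Schwarz inequality for the
kernel $\rho$ shows for $j<n$ that
\[|\rho(\sigma^j,\tau^n)-Q_{jn}|\leq\sqrt{2-2\rho(\sigma^j,\tau^j)}
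+|\rho(\tau^j,\tau^n)-Q_{jn}|\leq\varepsilon/2+\alpha\leq\varepsilon.\]
If in addition $\rho(\sigma^n,\tau^n)<v$, then
$(\sigma^1,\ldots,\sigma^n,\tau^n)\in B_\varepsilon$. By \eqref{eq:unlikely0}
and \eqref{eq:distant}, and as $b$ does not depend on $N$, the upper limit of
\eqref{eq:upper0} is at most $2^nb\,\omega(\alpha)+\theta M'<\En/2$. This
contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}
\label{sec:bary}
This step is the barycenter argument of Panchenko \cite{Pan13}.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
For (i), we may assume that $Q_{12}\leq Q_{13}\leq Q_{23}$, and we have to show
that $Q_{12}=Q_{13}$. If $Q_{23}=1$, this holds as $Q$ is a Gram matrix of unit
vectors. Otherwise, let $u\in(Q_{23},1)$ and $m\geq1$. Then $u>\rho_0$.

Proposition~\ref{prop:dup} preserves the property that all off-diagonal entries
are smaller than $u$, and by Lemma~\ref{lem:free}(i), it can be applied to any
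index. We duplicate each of the indices $2$ and $3$ exactly $m-1$ times. The
resulting matrix is the Gram matrix of unit vectors
$x,y_1,\ldots,y_m,z_1,\ldots,z_m$ with
\[x\cdot y_i=Q_{12},\qquad x\cdot z_i=Q_{13},\qquad y_i\cdot z_j=Q_{23}\]
for all $i,j$, and with $y_i\cdot y_j<u$ and $z_i\cdot z_j<u$ for $i\neq j$.
The averages $\bar y$ and $\bar z$ satisfy $|\bar y|^2,|\bar z|^2\leq u+1/m$
and $\bar y\cdot\bar z=Q_{23}$. Hence
\[Q_{13}-Q_{12}=x\cdot(\bar z-\bar y)\leq\sqrt{2(u+1/m-Q_{23})}.\]
We let $m\to\infty$ and $u\downarrow Q_{23}$ to obtain (i).

For (ii), we have $\rho_0=0$ by Proposition~\ref{prop:zero}. Suppose that
$Q\in\Gr_2$ is free and $Q_{12}<0$. For any $u\in(0,1)$, duplicating the index
$2$ as above yields $|Q_{12}|=|x\cdot\bar y|\leq\sqrt{u+1/m}$. This is false
for small $u$ and large $m$. By Lemma~\ref{lem:free}(i), all free matrices thus
have non-negative entries, and (i) applies to each of their principal
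$3\times3$ submatrices.
\end{proof}

\section{Proofs related to the Parisi formula}
\label{sec:proofs-parisi}
\subsection{Proof of Proposition \ref{prop:zero}}
We assume that $h=0$ and $q_0>0$. We compare the minimizer with two
competitors: one vanishes on a slightly longer interval, and the other is
bounded below by a small positive constant.

\begin{proof}[Proof in the Ising case]
Let $r_0=\xi'(q_0)$, let $(\mathsf B_r)$ be a standard Brownian motion, and set
$a(r)=\E[\partial_x\Phi_g(r,\mathsf B_r)^2]$. Convergence of convex functions
implies almost everywhere convergence of their derivatives. Hence $a$ is
continuous on $(0,L]$. For the same reason, the identity
\[\E\Phi_g(r_1,\mathsf B_{r_1})=\Phi_g(0,0)-\frac12\int_0^{r_1}g(r)a(r)\,dr,
\qquad r_1<L,\]
which is It\^o's formula for step functions, extends to general $g$ by
\eqref{eq:lip}. Its left-hand side equals $\Phi_{\tilde g}(0,0)$ for
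$\tilde g=g\one_{[r_1,L)}$. If $r_0<r_1<L$, then minimality of $g$ yields
$\int_{r_0}^{r_1}g\,(a-q)\leq0$. We divide by $\int_{r_0}^{r_1}g>0$ and let
$r_1\downarrow r_0$ to obtain
\begin{equation}\label{eq:a}
a(r_0)\leq q_0.
\end{equation}
If $r_0=L$, then \eqref{eq:a} holds as $a\leq1$.

Now let $g_s=\max(g,s)$ for small $s>0$, and let $f=\Phi_g(r_0,\cdot)$. As
$g>0$ on $(r_0,L)$, we have $\int_{r_0}^L|g_s-g|=o(s)$. By \eqref{eq:lip} and
the Cole--Hopf formula on $[0,r_0]$,
\[\Phi_{g_s}(0,0)=\frac1s\log\E e^{sf(\mathsf B_{r_0})}+o(s)
=\Phi_g(0,0)+\frac s2\operatorname{Var}f(\mathsf B_{r_0})+o(s).\]
Since $c_p>0$ for some $p\geq3$, the function $q$ is strictly concave, and
$q(0)=0$. Minimality of $g$ thus gives
\[\operatorname{Var}f(\mathsf B_{r_0})\geq\int_0^{r_0}q(r)\,dr
>\frac{r_0q_0}2.\]
However, $f$ is even, so its Hermite expansion has no term of degree one.
Therefore $\operatorname{Var}f(\mathsf B_{r_0})\leq r_0a(r_0)/2$, in
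contradiction to \eqref{eq:a}.
\end{proof}

\begin{proof}[Proof in the spherical case]
Let $\zeta$ be an admissible change of $\gamma$ that is supported in a fixed
interval $[0,t_*]$ with $\Gamma(t_*)>0$. It changes the functional in
\eqref{eq:cs} by
\[\frac12\int\zeta(t)\Big(\xi'(t)-\int_0^t\Gamma^{-2}\Big)dt
+O(\|\zeta\|_{L^1}^2).\]
The function $\Gamma$ is constant on $[0,q_0]$. If $q_0<1$, then the
competitors $\gamma\one_{[t_1,1)}$ with $t_1\downarrow q_0$ give
\[\xi'(q_0)\leq q_0/\Gamma(0)^2.\]
If $q_0=1$, then $\beta=\infty$, the functional equals
$(\xi'(1)\Delta+1/\Delta)/2$, and minimality in $\Delta$ gives the same
inequality. The competitors $\max(\gamma,s)$ with $s\downarrow0$ give
$\xi(q_0)\geq q_0^2/(2\Gamma(0)^2)$. Hence $q_0\xi'(q_0)\leq2\xi(q_0)$, which
is impossible as $c_p>0$ for some $p\geq3$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:energy}}
In the variable $r=\xi'(t)$, the Parisi equation depends on $\xi$ only through
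$L$. Such a parametrization is used e.\,g.\ by Mourrat \cite{Mou}. It allows us
to vary $\xi$ without differentiating $\Phi_g$.

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Write $X=X_N^\psi$, $\En=\En(\psi)$, and $\varphi(t)=\psi(t^\ell)$. For small
$s>0$, the field $H_N-sX$ is a mixed $p$-spin Hamiltonian with
\[\xi_s=\xi-2s\varphi+s^2\chi,\qquad
\chi(t)=\sum_k(a_k/c_{\ell k})^2t^{\ell k}.\]
We claim that
\begin{equation}\label{eq:slope}
F(\xi_s)\leq F(\xi)-s\En+o(s)\quad(s\downarrow0).
\end{equation}
In the spherical case, we insert the minimizer for $\xi$ into the functional
for $\xi_s$. As the functional is affine in $\xi$ and $\varphi'(1)=0$, this
gives \eqref{eq:slope}.

In the Ising case, $\xi_s'(1)=L+O(s^2)$. Let
$\hat\xi_s=(L/\xi_s'(1))\xi_s$. This multiplies the Gaussian part of the
Hamiltonian by $1+O(s^2)$, so $F(\hat\xi_s)=F(\xi_s)+O(s^2)$ by (G1). Let
$\hat q_s:[0,L]\to[0,1]$ be the inverse of $\hat\xi_s'$. Inserting $g$ into
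\eqref{eq:parisi} for $\hat\xi_s$ gives
\[F(\hat\xi_s)\leq F(\xi)-\frac12\int_0^L(\hat q_s(r)-q(r))g(r)\,dr.\]
A comparison of coefficients shows that
$(1-Cs)\xi'\leq\hat\xi_s'\leq(1+Cs)\xi'$ on $[0,1]$. As $\xi'(t)/t$ is
non-decreasing, it follows that $|\hat q_s-q|\leq C's$ uniformly. For
$r\in(0,L)$, the implicit function theorem gives
\[\lim_{s\downarrow0}\frac{\hat q_s(r)-q(r)}s
=\frac{2\varphi'(q(r))}{\xi''(q(r))}.\]
Dominated convergence and the substitution $r=\xi'(t)$ yield \eqref{eq:slope}.

Now fix $s>0$ with $F(\xi)-F(\xi_s)\geq3s\En/4$. On $A_N^\psi$, we have
$H_N\leq H_N-sX+sN\En/2$. For finite and for infinite $\beta$, this implies
\[D_N(A_N^\psi)\geq F_N(H_N)-F_N(H_N-sX)-s\En/2.\]
The expectation of the right-hand side converges to a number that is at least
$s\En/4$. By (G3), applied to $H_N$ and to $H_N-sX$, the sets $A_N^\psi$ are
costly.
\end{proof}

\section*{List of notation}
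{\small
\paragraph{The model (Section \ref{sec:model})}\mbox{}\\
$\Sigma_N$, $\lambda_N$, $G_N$: configuration space, uniform measure, Gibbs
measure\\
$H_N$, $H^0_N$, $\xi$: Hamiltonian, its Gaussian part, its covariance
function\\
$R$, $\rho=R^\ell$, $I$: overlap, overlap or its square, interval of values of
$\rho$

\paragraph{Costs (Section \ref{sec:cost})}\mbox{}\\
$F_N$, $\Lambda$, $D_N$: free energy, normalized distance to the maximal
energy, cost of a set\\
$\Gr_n$: positive semidefinite matrices with unit diagonal and entries in $I$

\paragraph{The Parisi formula (Section \ref{sec:parisi})}\mbox{}\\
$\gamma$, $q_0$, $\rho_0=q_0^\ell$: minimizer, and the point at which it
becomes positive\\
$K$, $\Pol$: exponents of $\rho$ in the covariance, span of their monomials\\
$X_N^\psi$, $\En(\psi)$: Gaussian field and energy associated with $\psi$
}

\end{document}
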